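\documentclass[12pt]{article}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\G}{{\mathcal G}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\H}{{\mathbb H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CLE}{\mathrm{CLE}_4}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Percolation of random $3$-webs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the union of three independent uniform dimer covers of $\Z^2$ has a unique infinite component, and that the diameters of its faces and finite components have exponential tails. Thus the $n$-fold dimer model percolates exactly when $n\ge3$. As an application, in the triple-dimer model on the half plane all boundary nodes lie in one component with probability tending to one, whatever the reduced web. The proof uses the recent convergence theorem for double dimer loops, together with a new property of $\CLE$: its gasket can be cut with a number of $\eps$-disks that is polynomial in $\log(1/\eps)$.
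\end{abstract}

\section{Introduction}

A dimer cover of a graph is a set of edges meeting every vertex exactly once. On the square lattice the uniformly random dimer cover is exactly solvable, and its height function converges to the Gaussian free field \cite{Ken00,Ken01}.

Two independent covers together form doubled edges and disjoint loops. This \emph{double dimer model} is critical. On $\Z^2$ its components are finite, and infinitely many loops surround each point \cite{KOS}. Kenyon and Wilson \cite{KW} computed its boundary connection probabilities. In \cite{Ken14,Dub,BC,BW} the homotopy classes of its loops were shown to converge to those of the conformal loop ensemble $\CLE$. Convergence of the loops as curves was proved recently, for the half plane in \cite{OAI} and for the Aztec diamond by Li \cite{Li}.

With three covers the strands can branch, and their union is a \emph{$3$-multiweb} \cite{FLL,DKS}. Kuperberg's skein relations \cite{Kup} rewrite it as a sum of \emph{reduced} webs. Douglas, Kenyon and Shi \cite{DKS} enumerated these on the annulus and the pair of pants. Kenyon and Shi \cite{KS} found the probability of each reduced web in a disk with boundary nodes, and showed that these probabilities have conformally invariant limits. Lafay, Le and Roussillon \cite{LLR} related the limits to $W_3$ conformal blocks.

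These results describe the web after reduction. A skein relation can disconnect a web, so they leave open the shape of the random web itself. In particular they do not say whether it is critical, with components and faces at all scales. We show that it is supercritical. Our main result, Theorem \ref{main}, states that for $n\ge3$ covers
$$\Pr\left(\begin{array}{c}\text{some dual path from a given face to distance $r$}\\ \text{crosses fewer than $cr$ edges of the web}\end{array}\right)\le Ce^{-cr}.$$
It follows that the web on $\Z^2$ has a unique infinite component (Theorem \ref{infinite}).

For an illustration, place four nodes of alternating type at $z_1<z_2<z_3<z_4$ on the boundary of the half plane, all with the same color. The reduced web then always consists of two disjoint strands. By \cite{KS} it joins $z_1$ to $z_2$ with limiting probability
$$\frac{(z_4-z_1)(z_3-z_2)}{(z_4-z_2)(z_3-z_1)}.$$
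Before reduction, however, the four nodes lie in a single component with probability tending to $1$. We prove this for any number of nodes in Section \ref{nodescn}. In Section \ref{limitscn} we show that the dual graph of the web, with its graph distance, scales to a deterministic normed plane.

The result behind these statements is Theorem \ref{two}: the $\CLE$ loops of two free fields which are not perfectly correlated leave no continuum uncrossed. For independent fields this follows from the phase transition of the Brownian loop soup, due to Sheffield and Werner \cite{SW}. That case is the one relevant to four covers. With three covers any two pairs share a cover, and the fields have correlation $1/2$. The closest other result we know is that of Aru, Garban and Sep\'ulveda \cite{AGS}, who showed by a different method that a vector-valued discrete free field does not stay bounded along long paths. Our Theorems \ref{cut} and \ref{two} use only published results. The lattice theorems also use the main theorem of the preprint \cite{OAI}, quoted below as Theorem \ref{loops}.

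The proof has three steps. First we show that $\CLE$ loops can be linked into circuits with very few gaps of size $\eps$, so that every path which crosses no loop must visit one of $O(\log^4(1/\eps))$ disks. For this we grow a cluster of loops in layers. The idea comes from the growth process of Werner and Wu \cite{WWb}, which also underlies the $\CLE$ metric \cite{KKMT}. Second, near a path which crosses no loop of the other ensemble, the averages of the other field must stay bounded in mean square over many scales. The third cover makes this polynomially unlikely at each of our disks, and a union bound shows that there are no macroscopic faces. Third, we improve this to exponential decay by a Peierls argument. Dimers have long-range correlations, so here we use a uniform mixing estimate for spanning trees (Lemma \ref{mixing}), and work only with those dimers that the trees determine locally.

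\section{Definitions and background}

\subsection{The graph}

Call a vertex of $\Z^2$ \emph{odd} if both its coordinates are odd and \emph{even} if both are even. These vertices are black and the others are white. Write $\Lambda_r(x)=x+[-r,r]^2$. The letters $c,C$ denote positive constants which may change from line to line.

To make a \emph{Temperleyan graph}, take a simple closed polygon in the lattice of odd vertices, keep the part of $\Z^2$ on or inside it, and delete one odd vertex of the polygon, called the \emph{root}. Give its dimer covers the uniform measure. When the polygons exhaust $\Z^2$ or the half plane $\Z\times\Z_{\ge1}$ and the roots go to infinity, these measures converge locally \cite{BP,Ken00,KPW}. We call the limits uniform as well. On $\Z^2$ the limit is the measure of maximal entropy, which is translation invariant and mixing.

\subsection{Webs}

Let $D_1,\dots,D_n$ be independent uniform dimer covers. Their union $m$ is the random $n$-multiweb of \cite{DKS}. Multiplicities will play no role, and we call $m$ simply the \emph{web}. Unless stated otherwise $n=3$.

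A \emph{dual path} is a nearest-neighbor path in $\Z^2+(\frac12,\frac12)$. It is \emph{vacant} if it crosses no edge of $m$. Two dual vertices lie in the same face of $m$ exactly when a vacant path joins them.

\subsection{Spanning trees}\label{treescn}

Given a dimer cover, draw an \emph{arrow} of length $2$ from each black vertex through its white partner. By Temperley's bijection \cite{KPW}, the odd arrows form a uniform spanning tree oriented toward the root. The even arrows form the dual tree. This is a wired uniform spanning tree, whose root is the outer face. The \emph{branch} from a black vertex is the path obtained by following the arrows. The \emph{past} of $u$ is the set of vertices whose branch contains $u$.

We use two facts about the wired uniform spanning tree of mesh $\delta$ in a domain $O$ which is a square or a half plane.
\begin{itemize}
\item[(T1)] (Schramm's finiteness lemma \cite{Sch}; see also \cite{BLR}.) Fix a bounded set $\Lambda$ and $\rho,\theta>0$. Let $F\subset O$ be a finite set which is sufficiently dense near $\Lambda$. Then for small $\delta$, with probability at least $1-\theta$, every branch from $\Lambda$ reaches $\partial O$ or a branch from $F$ before it has moved distance $\rho$.
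\item[(T2)] The branch from a fixed point $a$ is a loop-erased random walk, and converges in law to a simple arc \cite{Sch,LSW}. The arc is contained in a Brownian trace, so it almost surely misses any fixed point of $\overline O\setminus\{a\}$.
\end{itemize}

\subsection{Loop ensembles and the free field}\label{clescn}

A $\CLE$ in a simply connected domain $O$ is a random collection of disjoint, non-nested simple loops in $O$. A \emph{filled loop} is a loop together with its interior. The following facts are from \cite{SW}.
\begin{itemize}
\item[(C1)] The law is conformally invariant. Each fixed point is almost surely in the interior of a loop. In a Jordan domain only finitely many loops have diameter above any given positive number.
\item[(C2)] The loops are the outer boundaries of the outermost clusters of a Brownian loop soup. In particular, if $O'\subset O$, the two ensembles can be coupled so that the interior of each loop for $O'$ lies in the interior of a loop for $O$.
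\item[(C3)] Let $O'\subset O$ be simply connected. Remove from $O'$ the filled loops which are not contained in it. Given these loops, the others form independent $\CLE$'s in the components of what remains.
\end{itemize}

A \emph{nested} $\CLE$ $\Gamma$ in the upper half plane $\H$ is obtained by sampling a $\CLE$, then an independent one inside each loop, and so on. The finiteness in (C1) holds for $\Gamma$ as well (see \cite{BC}), where diameters are measured after a fixed M\"obius map to the unit disk $\D$. So each fixed point is almost surely surrounded by arbitrarily small loops. The \emph{gasket} $\Upsilon_j$ is the complement in $\H$ of the interiors of the loops of generation $j$. We regard $\H$ as the interior of the single loop of generation $0$.

A \emph{continuum} is a compact connected subset of $\H$ with more than one point. It \emph{crosses} a loop if it meets both the interior and the exterior of the loop. If a continuum $K$ crosses no loop of $\Gamma$, then every loop whose interior meets $K$ has diameter at least that of $K$. There are only finitely many such loops, so
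\be\label{ingasket}K\subset\Upsilon_j\quad\text{for some }j.\ee

By a \emph{free field} we mean the zero-boundary Gaussian free field, normalized so that in $\H$ its covariance is $G(z,w)=\log|(z-\bar w)/(z-w)|$. Give the loops of $\Gamma$ independent uniform signs $\sigma_\ell$. By a theorem of Miller and Sheffield (see \cite{ASW} for a proof),
\be\label{MS}\phi=\pi\sum_{\ell\in\Gamma}\sigma_\ell\,1_{\mathrm{int}(\ell)}\ee
is a free field. The sum converges in $L^2$ against bounded test functions of compact support. Given the first $j$ generations and their signs, the rest of the sum consists of independent free fields in the components of $\H\setminus\Upsilon_j$.

\subsection{Double dimer loops}

Now take $D_1,D_2,D_3$ on the half plane and scale the lattice by $\delta$. The centered height function $h_i^\delta$ of $D_i$ is constant on lattice faces and vanishes on the outer face. Across an edge $e$ with its black vertex on the left it increases by $1_{e\in D_i}-\Pr(e\in D_i)$.

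By Kenyon's theorem, $\sqrt2\pi h_i^\delta$ converges to a free field when tested against smooth functions of compact support, both in law and in variance. (See \cite{Ken00,Ken01} for bounded domains. The proof is the same in the half plane, where the inverse Kasteleyn matrix is given by reflection; see also \cite{BI}.)

The union $D_i\cup D_j$ consists of doubled edges and finite loops \cite{Dub}. Let $\Gamma_{ij}^\delta$ be the collection of loops. Then $h_i^\delta-h_j^\delta=\sum_\ell\sigma_\ell1_{\mathrm{int}(\ell)}$. Given the loops, the signs $\sigma_\ell$ are independent and uniform, because the two covers can be exchanged along any loop.

\begin{theorem}[\cite{OAI}]\label{loops}
As $\delta\to0$, $\Gamma_{12}^\delta$ converges in law to nested $\CLE$ in $\H$. Here two collections are $\rho$-close if, after mapping $\H$ to $\D$, there is a partial bijection between them which covers all loops of diameter greater than $\rho$ and pairs loops at uniform distance at most $\rho$, up to reparametrization.
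\end{theorem}

\begin{lemma}\label{joint}
Every sequence $\delta\to0$ has a subsequence along which the signed collections $\Gamma_{ij}^\delta$ and the fields $\sqrt2\pi h_i^\delta$ converge jointly in law, to signed nested $\CLE$'s $\Gamma_{ij}$ and free fields $g_i$. The field $g_3$ is independent of $(g_1,\Gamma_{12})$, and the field (\ref{MS}) of $\Gamma_{13}$ is $(g_1-g_3)/\sqrt2$.
\end{lemma}

\begin{proof}
We test the fields against a countable dense set of smooth functions $f$. Each marginal converges, so joint subsequential limits exist. Independence passes to the limit.

Let $Y^\delta=\pi(h_1^\delta-h_3^\delta,f)$, and let $Y_\rho^\delta$ be the contribution to it from loops of diameter greater than $\rho$. Since the signs are independent,
$$\E(Y^\delta-Y^\delta_\rho)^2+\E(Y_\rho^\delta)^2=\E(Y^\delta)^2\longrightarrow G(f,f).$$
The limiting loops have zero area. So for all but countably many $\rho$ the pair $(Y^\delta,Y^\delta_\rho)$ converges to $(Y,Y_\rho)$, where $Y=(g_1-g_3,f)/\sqrt2$ and $Y_\rho$ is the corresponding partial sum of (\ref{MS}). By Fatou's lemma, $\E(Y-Y_\rho)^2+\E Y_\rho^2\le G(f,f)$. As $\rho\to0$ we have $Y_\rho\to(\phi,f)$ in $L^2$, and $\E(\phi,f)^2=G(f,f)$. Hence $Y=(\phi,f)$.
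\end{proof}

\section{Cutting the gasket}

In this section and the next we write $\eps=\eps_n=4^{-n}$.

\subsection{Long loops}

The value $\kappa=4$ is the threshold for $\SLE_\kappa$ to touch the boundary. We use this through the following estimate.

\begin{lemma}\label{long}
For $t\ge1$, the loop of a $\CLE$ which surrounds $z$ has a point at hyperbolic distance at least $t$ from $z$ with probability at least $c/t^2$.
\end{lemma}

\begin{proof}
We work in $\H$ and may assume that $t$ is large. Let $\gamma$ be an independent one-sided restriction curve of exponent $1/4$ from $0$ to $\infty$. It avoids the half-disk of radius $\rho$ about a point $x>\rho$ with probability $(1-\rho^2/x^2)^{1/4}$. Attach to $\gamma$ all loops which meet it, and let $\eta$ be the right boundary of the closure of the resulting set. By \cite{WWa}, $\eta$ is a chordal $\SLE_4$. By \cite{SZ} and \cite{AK} respectively,
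$$\Pr\big(\eta\text{ meets }[1,2]\times[0,s]\big)\ge\frac c{\log(1/s)},\qquad \Pr\big(\dist(\eta,x)\le r\big)\le \frac{Cr}x .$$

Take $s=e^{-2t}$ and $r=c_1/t$, and let $A=[\frac12,\frac52]\times[0,r]$. Covering $A$ by $O(1/r)$ half-disks of radius $2r$ shows that $\gamma$ meets $A$ with probability $O(r)$. Thus if $c_1$ is small, the following holds with probability at least $c/t$: the curve $\eta$ meets $[1,2]\times[0,s]$ but neither vertical side of $A$, and $\gamma$ misses $A$.

On this event some loop attached to $\gamma$ has a point in $A$ of height at most $2s$. This loop must leave $A$. It cannot meet a vertical side, since $\eta$ would then meet that side between the loop and the real axis. So it meets the top side. The top side is covered by $O(t)$ hyperbolic unit disks centered on it. For one of these disks $B$, with center $z$, the event
$$E_1=\{\text{some filled loop meets both $B$ and }\{\mathrm{Im}\le2s\}\}$$
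therefore has probability at least $c/t^2$.

Let $E_2$ be the event that $B$ is contained in one filled loop. It occurs if a loop of the soup surrounds $B$, so its probability is a positive constant. Both events are increasing in the loop soup, and the Harris--FKG inequality gives $\Pr(E_1\cap E_2)\ge c/t^2$. On $E_1\cap E_2$ the loop around $z$ reaches hyperbolic distance $\log(r/2s)\ge t$ from $z$. By conformal invariance the bound holds for every $z$.
\end{proof}

\subsection{Chains of loops}

\begin{lemma}\label{chain}
Let $Q$ be an open rectangle and take a $\CLE$ in a simply connected domain containing $Q$. With probability at least $1-Ce^{-cn}$, the two short sides of $Q$ are joined by a path in $\overline Q$ which is covered by the interiors of the loops and $2n^3$ open disks of radius $2\eps_n$. The constants depend only on $Q$.
\end{lemma}

\begin{proof}
By (C2) we may assume that the domain is $Q$. Let $z$ be its center and $I$ a short side. Say that $w\in\overline Q$ has \emph{cost at most $k$} if there is a path in $\overline Q$ from $I$ to $w$ which, except for $w$ itself, is covered by interiors of loops and $k$ open disks of radius $2\eps$. Points of $I$ have cost $0$. If $w$ has cost at most $k$ and $w'\in\overline Q$ has $|w-w'|<2\eps$, then $w'$ has cost at most $k+1$. So does every point of a filled loop containing $w'$. Since $z$ lies in the interior of a loop, it suffices to show that $z$ has cost at most $n^3$ with the stated probability, and then to repeat the argument for the other short side.

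We define decreasing simply connected domains $O_k\ni z$, starting with $O_0=Q$. Put $J_k=I\cup(\partial O_k\cap Q)$. If $\dist(z,J_k)\le\eps$, stop. Otherwise let $O_k'$ be the component of $z$ in $\{w\in O_k:\dist(w,J_k)>\eps\}$, which is simply connected. If the loop around $z$ is not contained in $O_k'$, stop. Otherwise remove from $O_k'$ the filled loops not contained in it, and let $O_{k+1}$ be the component of $z$. By (C3), given $O_0,\dots,O_k$ the loops in $O_k$ form a $\CLE$ in $O_k$.

Every point of $\partial O_k'\cap Q$ is within distance $\eps$ of $J_k$. By the finiteness in (C1), every point of $\partial O_{k+1}\cap Q$ lies on $\partial O_k'$ or in a filled loop meeting $\partial O_k'$. By induction, points of $J_k$ have cost at most $k$. For the same reason, if we stop at step $k$ then $z$ has cost at most $k+1$.

It remains to show that we stop at each step with conditional probability at least $c/n^2$. Let $f:\D\to O_k$ be conformal with $f(0)=z$. A Brownian path from $z$ which exits $Q$ through $I$ exits $O_k$ through $J_k$. So the radial limit of $f$ lies in $J_k$ for a set of angles of measure at least $c$. Moreover, by Cauchy--Schwarz,
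$$\int_0^{2\pi}\Big(\int_{1-\eps^3}^1|f'(re^{i\theta})|\,dr\Big)^2d\theta\le2\eps^3\,\mathrm{Area}(Q).$$
So the inner integral exceeds $\eps$ only for a set of angles of measure $O(\eps)$. For large $n$ there is thus a set $\Theta$ of angles, of measure at least $c$, such that $f(re^{i\theta})$ is within $\eps$ of $J_k$ whenever $\theta\in\Theta$ and $r\ge1-\eps^3$.

By Lemma \ref{long}, the loop around $0$ in $\D$ reaches radius $1-\eps^3$ with probability at least $c/n^2$. By rotation invariance it does so at an angle in $\Theta$ with probability at least $c/n^2$, for a smaller $c$. In that case we stop.
\end{proof}

\begin{theorem}\label{cut}
Let $\Gamma$ be a nested $\CLE$ in $\H$. There are sets $X_n\subset\eps_n\Z^2$ determined by $\Gamma$, with $|X_n|\le8n^4$, such that the following holds almost surely. Every continuum $K$ which crosses no loop of $\Gamma$ satisfies $\dist(K,X_n)\le3\eps_n$ for all large $n$.
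\end{theorem}

\begin{proof}
Fix $j\ge1$ and concentric closed squares $S'\subsetneq S\subset\H$ with rational corners. The annulus between them is the union of four overlapping rectangles. Suppose that $S$ lies in the interior of a loop of generation $j-1$. Conditionally on the first $j-1$ generations, apply Lemma \ref{chain} to generation $j$ in each of the rectangles, and move the centers of the disks to $\eps_n\Z^2$. With probability at least $1-Ce^{-cn}$ there are $8n^3$ grid points whose open $3\eps_n$-disks, together with the interiors of the loops of generation $j$, contain long crossings of all four rectangles. Select the first such set of points in some fixed order. If there is none, or if our supposition on $S$ fails, select nothing.

Enumerate the triples $(j,S',S)$ and let $X_n$ be the union of the sets selected for the first $n$ of them. By Borel--Cantelli, almost surely each triple satisfying the supposition has its four crossings for all large $n$.

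Let $K$ cross no loop, and take the least $j$ in (\ref{ingasket}). Then $K$ has a point $w$ in the interior of a loop of generation $j-1$. Choose $S$ inside this loop so that $w$ is in the interior of $S'$ and $K\not\subset S$. The four crossings separate $w$ from the outside of $S$, so $K$ meets one of them. Since $K\subset\Upsilon_j$, it does so in one of the disks.
\end{proof}

\section{Two loop ensembles}

Let $\phi_k(x)$ be the average of a field $\phi$ over the annulus $\{2^{-k}<|z-x|<2^{1-k}\}$. Call a point $x\in\eps_n\Z^2$ with $\mathrm{Im}\,x>2^{-n}$ \emph{$(M,n)$-calm} for $\phi$ if
$$\sum_{k=n+1}^{2n}\phi_k(x)^2\le Mn.$$
We show that all points near the gasket are calm, whereas a point chosen in advance is unlikely to be calm.

\begin{lemma}\label{calm}
Let $\phi$ be given by (\ref{MS}). For each $j$ there is a constant $M_j$ with the following property. Almost surely, for each compact $S\subset\H$ and all large $n$, every $x\in S\cap\eps_n\Z^2$ with $\dist(x,\Upsilon_j)\le3\eps_n$ is $(M_j,n)$-calm.
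\end{lemma}

\begin{proof}
Condition on the first $j$ generations and their signs. Then $\phi$ is the sum of a function bounded by $\pi j$ and a free field $\phi'$ in $O=\H\setminus\Upsilon_j$. The components of $O$ are simply connected, so Ancona's Hardy inequality \cite{Anc} gives
$$\int_O\frac{u^2}{\dist(\cdot,\partial O)^2}\le16\int_O|\nabla u|^2,\qquad u\in H^1_0(O).$$
Suppose $\dist(x,\Upsilon_j)\le3\eps_n$ and $n<k\le2n$. Points of $O$ in the $k$th annulus are within $5\cdot2^{-k}$ of $\partial O$. Hence $u_k(x)^2$ is at most a constant times the integral of $u^2/\dist(\cdot,\partial O)^2$ over that annulus. The annuli are disjoint, so $\sum_ku_k(x)^2\le C\int|\nabla u|^2$.

This says that the covariance matrix of the Gaussian vector $(\phi'_k(x))_{n<k\le2n}$ has operator norm at most an absolute constant $C_0$. Therefore
$$\E\exp\Big(\frac1{4C_0}\sum_k\phi_k'(x)^2\Big)\le2^{n/2},\qquad\Pr\Big(\sum_k\phi'_k(x)^2>16C_0n\Big)\le2^{n/2}e^{-4n}.$$
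There are $O(16^n)$ grid points in $S$, and $16\sqrt2<e^4$. Borel--Cantelli gives the lemma with $M_j=2\pi^2j^2+32C_0$.
\end{proof}

\begin{lemma}\label{notcalm}
Let $\psi$ be a free field, $\chi$ a deterministic field and $a\ne0$. The probability that a given $x$ is $(M,n)$-calm for $a\psi+\chi$ is at most $Ce^{-cn}$, where $c,C$ depend only on $a$ and $M$.
\end{lemma}

\begin{proof}
Put $\phi=a\psi+\chi$. Fix a large integer $q$, suppose $n\ge2q$, and let $b=\lfloor n/2q\rfloor$. For $1\le r\le q$ and $0\le i<b$ set
$$Z_{r,i}=\phi_{k+q}(x)-\phi_k(x),\qquad k=n+2qi+r.$$
No index is used twice, so at a calm point $\sum_{r,i}Z_{r,i}^2\le2Mn$. Then for some $r$ we have $\sum_iZ_{r,i}^2\le2Mn/q\le8Mb$.

The average of $\psi$ on the circle of radius $e^{-t}$ about $x$ has the increments of a standard Brownian motion in $t$. So for fixed $r$ the $Z_{r,i}$ are independent Gaussians, of variance at least $v=a^2(q-1)\log2$. Whatever their means, $\E e^{-Z_{r,i}^2}\le(1+2v)^{-1/2}$. The probability in question is therefore at most $q\,e^{8Mb}(1+2v)^{-b/2}$. This is at most $qe^{-b}$ if $q$ is large enough.
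\end{proof}

\begin{theorem}\label{two}
Let $\Gamma,\Gamma'$ be nested $\CLE$'s in $\H$ on the same probability space, and let $\phi$ be a field (\ref{MS}) built from $\Gamma'$. Suppose that $\phi=a\psi+\chi$, where $a\ne0$ and $\psi$ is a free field independent of $(\chi,\Gamma)$. Then almost surely every continuum crosses a loop of $\Gamma$ or of $\Gamma'$.
\end{theorem}

\begin{proof}
Take the sets $X_n$ of Theorem \ref{cut} for $\Gamma$. Condition on $(\chi,\Gamma)$ and apply Lemma \ref{notcalm}. The probability that $X_n$ contains an $(M,n)$-calm point is at most $Cn^4e^{-cn}$. So almost surely, for every integer $M$, this happens for only finitely many $n$.

Suppose that $K$ crosses no loop of either ensemble. By (\ref{ingasket}), $K$ lies in the $j$th gasket of $\Gamma'$ for some $j$. By Theorem \ref{cut}, for all large $n$ some $x\in X_n$ is within $3\eps_n$ of $K$. By Lemma \ref{calm} this point is $(M_j,n)$-calm for large $n$, a contradiction.
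\end{proof}

By Lemma \ref{joint} the theorem applies to $\Gamma=\Gamma_{12}$ and $\Gamma'=\Gamma_{13}$, with $\psi=g_3$.

\section{Percolation}

\subsection{Mixing for spanning trees}

Fix $x\in2\Z^2$, an even integer $R\ge4$ and a large power of two $L$. Let $\G$ be a Temperleyan graph which agrees in $\Lambda_{LR+2}(x)$ with $\Z^2$. We also allow $x$ to be on the real axis and $\G$ to agree there with the half plane. Let $V$ and $W$ be the sets of odd vertices of $\G$ in $\Lambda_{4R}(x)$ and $\Lambda_{LR}(x)$. Let $\Pr_W$ be the law of the oriented uniform spanning tree on $W$ in which all odd vertices outside $W$ are identified to form the root.

\begin{lemma}\label{mixing}
There are absolute constants $L,C_1$ such that, for any arrows $\xi$ on $V$ and any possible configuration $\zeta$ of the odd arrows outside $W$,
$$C_1^{-1}\Pr\nolimits_W(\xi)\le\Pr(\xi\mid\zeta)\le C_1\Pr\nolimits_W(\xi).$$
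\end{lemma}

\begin{proof}
We may assume that $\xi$ has no cycle. Let $P_\xi$ be the transition matrix of the chain on odd vertices which follows $\xi$ on $V$, follows $\zeta$ outside $W$, is a simple random walk elsewhere, and is killed at the root. We write $\xi=\emptyset$ for the chain which is a simple random walk on $V$ too. By the matrix-tree theorem,
$$\Pr(\xi\mid\zeta)=\frac{\det(I-P_\xi)}{\det(I-P_\emptyset)}\prod_{v\in V}\frac1{\deg v}.$$
The same formula with both matrices restricted to $W$ gives $\Pr_W(\xi)$.

For $v\in V$ and $s\notin W$, let $A_\xi(v,s)$ be the probability that the chain from $v$ first leaves $W$ at $s$. Let $B(s,v)$ be the probability that the chain from $s$ first enters $V$ at $v$. The matrix $B$ does not depend on $\xi$. The Schur complement of the $W$ block of $I-P_\xi$ is $(I-T)(I-BA_\xi)$, where $T$ records the steps between successive visits to $W^c$ which avoid $V$. The factor $\det(I-T)$ is nonzero and does not depend on $\xi$, so
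\be\label{ratio}\frac{\Pr(\xi\mid\zeta)}{\Pr_W(\xi)}=\frac{\det(I-A_\xi B)}{\det(I-A_\emptyset B)}.\ee

We next compare exit distributions, omitting $x$ from the notation for boxes. Let $8R\le t\le LR/2$ and let $u$ be nonnegative and $P_\xi$-harmonic in $\Lambda_{2t}$. Its extreme values on $\Lambda_t$ are attained on the outermost layer of $\Lambda_t$. It is harmonic in the usual sense on $\Lambda_{2t}\setminus\Lambda_{t/2}$, after reflection in the real axis in the half plane case. So the discrete Harnack inequality \cite{LL} gives
\be\label{harnack}\max_{\Lambda_t}u\le C\min_{\Lambda_t}u.\ee
Applied to $u-\min_{\Lambda_{2t}}u$, this shows that the oscillation of $u$ decreases by a factor $1-1/C$ from $\Lambda_{2t}$ to $\Lambda_t$.

Now let $u(v)$ be the probability of leaving $W$ at $s$, starting from $v\in W$. Fix $v_0\in V$. If $L$ is large, iterating the oscillation bound gives
\be\label{rows}|A_\xi(v,s)-A_\xi(v_0,s)|\le\tfrac14A_\xi(v_0,s)\qquad(v\in V).\ee
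Let $g(v)$ be the probability of leaving $W$ at $s$ without entering $V$. On the outermost layer $\Sigma$ of $\Lambda_{LR/2}$ we have $g\le u\le g+(1-c)\max_\Sigma u$, since from there the walk leaves $W$ before entering $V$ with probability at least $c$. With (\ref{harnack}) this shows that $A_\xi(v_0,s)$ is within a constant factor of $\max_\Sigma g$, which does not depend on $\xi$. Hence the quantity
$$\kappa_\xi=\sum_sA_\xi(v_0,s)\Big(1-\sum_vB(s,v)\Big)$$
is within a constant factor of $\kappa_\emptyset$.

Finally write $A_\xi B={\bf1}\nu+E$, where $\nu$ is the row of $A_\xi B$ indexed by $v_0$ and $\bf1$ is the column of ones. Then $\nu{\bf1}=1-\kappa_\xi$. By (\ref{rows}), $|E(v,v')|\le\nu(v')/4$ and $\|E{\bf1}\|_\infty\le\kappa_\xi/4$. The formula for the determinant of a rank-one perturbation gives
$$\det(I-A_\xi B)=\det(I-E)\,\big(\kappa_\xi-\nu(I-E)^{-1}E{\bf1}\big).$$
Since $|\mathrm{tr}\,E^k|\le4^{-k}$, the first factor lies in $[\frac34,\frac43]$. Since $\|(I-E)^{-1}\|_\infty\le\frac43$, the second lies in $[\frac23\kappa_\xi,\frac43\kappa_\xi]$. These bounds hold for $\xi=\emptyset$ too, so (\ref{ratio}) is bounded above and below.
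\end{proof}

\subsection{Settled dimers}

Lemma \ref{mixing} does not control all the dimers in a box, because the orientation of the even tree depends on the configuration far away. We therefore keep only the dimers which can be read off from the unoriented trees.

Say that a black vertex $u$ is \emph{settled} in a box $\Lambda$ if there is an edge $e$ of its tree at $u$ such that, when $e$ is deleted, the component of $u$ lies in $\Lambda$ and does not contain the root. In that case the arrow at $u$ runs along $e$. Indeed the component has one more vertex than it has edges, and different arrows use different edges. We then call the dimer at $u$ settled too. Equivalently, $u$ is settled when its past lies in $\Lambda$.

Call $x\in2\Z^2$ \emph{bad} if some dual path starting in $\Lambda_R(x)$ exits $\Lambda_{2R}(x)$ without crossing a dimer of $D_1$, $D_2$ or $D_3$ which is settled in $\Lambda_{3R}(x)$. This event depends only on the unoriented trees in $\Lambda_{3R+2}(x)$, and so only on the odd arrows in $\Lambda_{4R}(x)$.

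For the next two lemmas take the half plane and $x_R=(0,2LR)$, and scale by $\delta=1/R$. Let $U_i^\delta$ be the scaled set of black vertices in $\Lambda_{2R+1}(x_R)$ which are not settled in $\Lambda_{3R}(x_R)$ for $D_i$.

\begin{lemma}\label{unsettled}
Let $U$ be a subsequential limit in law of $U_i^\delta$ in the Hausdorff topology. Almost surely $U$ is contained in a finite union of simple arcs. Each fixed point almost surely lies outside $U$.
\end{lemma}

\begin{proof}
Consider first the even vertices, whose tree is wired. An unsettled vertex lies on the branch from a vertex of $\Lambda_{3R+2}(x_R)\setminus\Lambda_{3R}(x_R)$, at distance at least $R-1$ from the start of that branch. By (T1) with $\rho=1/2$, with probability at least $1-\theta$ all such vertices lie on the branches from a fixed finite set $F$. We may choose $F$ to avoid any given point. Both claims now follow from (T2) on letting $\theta\to0$.

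The same argument applies to the odd vertices under $\Pr_W$, where their tree is wired. By Lemma \ref{mixing} the law of the unsettled odd vertices in the half plane is at most $C_1$ times their law under $\Pr_W$, and this inequality passes to weak limits.
\end{proof}

\begin{lemma}\label{bad}
The probability $p_R$ that $x_R$ is bad in the half plane tends to $0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence of any given sequence. Choose one along which the objects of Lemma \ref{joint} and the sets $U_i^\delta$ converge jointly, and couple the configurations so that the convergence is almost sure. The limit $U_1$ is independent of $(U_2,U_3,\Gamma_{23})$, and likewise with the indices permuted.

Cover each $U_i$ by finitely many simple arcs, in a way depending only on $U_i$, and let $Z_i$ be a countable set containing a dense subset of each arc. By independence and Lemma \ref{unsettled}, almost surely every point of $Z_1$ lies outside $U_2\cup U_3$ and is surrounded by arbitrarily small loops of $\Gamma_{23}$. The corresponding statements hold for $Z_2$ and $Z_3$. Assume these statements and the conclusion of Theorem \ref{two}. We claim that $x_R$ is then bad for only finitely many $R$, which proves the lemma.

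Suppose not. Call a continuum \emph{admissible} if it is a subsequential Hausdorff limit of scaled dual paths in $\Lambda_{2R+1}(x_R)$ which cross no settled dimer. Then an admissible continuum $K$ exists. We make two observations.

First, for $z\in K$ there is an admissible continuum containing $z$ inside any neighborhood of $z$. It is obtained by taking limits of short pieces of the paths.

Second, an admissible continuum disjoint from $U_i\cup U_j$ crosses no loop of $\Gamma_{ij}$. Indeed its approximating paths eventually stay away from $U_i^\delta\cup U_j^\delta$, and so cross no edge of $D_i\cup D_j$. The winding number of each loop of $\Gamma_{ij}^\delta$ is therefore constant along them. Since the loops converge uniformly, the limit cannot meet both sides of a loop of $\Gamma_{ij}$.

If $K$ has a point outside $U_1\cup U_2\cup U_3$, these observations give a continuum which crosses no loop of $\Gamma_{12}$ or $\Gamma_{13}$. This contradicts Theorem \ref{two}. Otherwise $K$ lies in the union of our arcs. One of the arcs then contains a nonempty relatively open subset of $K$, so $K$ contains a subarc of it. Hence $K$ contains a point $z$ of some $Z_i$, say of $Z_1$. Since $z\notin U_2\cup U_3$, there is a continuum containing $z$ which crosses no loop of $\Gamma_{23}$. This is impossible because $z$ is surrounded by arbitrarily small loops.
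\end{proof}

\subsection{Main result}

\begin{theorem}\label{main}
There are constants $c,C>0$ with the following property. Let $\G$ be $\Z^2$, the half plane or a Temperleyan graph, and let $m$ be the union of $n\ge3$ independent uniform dimer covers of $\G$. Let $x$ be a dual vertex such that $\G$ agrees with $\Z^2$ in $\Lambda_r(x)$. Then with probability at least $1-Ce^{-cr}$, every dual path from $x$ to the outside of $\Lambda_r(x)$ crosses at least $cr$ edges of $m$.
\end{theorem}

\begin{proof}
Adding covers only adds edges, so we take $n=3$. The event depends on finitely many edges, so we may take $\G$ finite. We may also assume that $r$ is large.

Apply Lemma \ref{mixing} to each of the three covers, once in $\G$ and once in the half plane. Whatever the odd arrows outside $\Lambda_{LR}(y)$, the conditional probability that $y$ is bad is at most $q=C_1^6p_R$. By Lemma \ref{bad} we can fix $R$ so that $q$ is as small as we wish.

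Tile the plane by the boxes $\Lambda_R(y)$, $y\in2R\Z^2$, and put $l=\lfloor r/8R\rfloor$. There are at most $4^l$ self-avoiding chains of $l$ adjacent tiles starting with the tile of $x$. For every tile in such a chain, $\Lambda_{LR+2}(y)\subset\Lambda_r(x)$. In each chain mark $k=\lceil l/(L+1)^2\rceil$ tiles whose centers are congruent modulo $2R(L+1)$, so that their boxes $\Lambda_{LR}(y)$ are disjoint. Let $\mathcal E(x,r)$ be the event that in some chain at least half of the marked centers are bad. If $q$ is small enough in terms of $L$,
\be\label{peierls}\Pr(\mathcal E(x,r))\le4^l2^kq^{k/2}\le e^{-l}.\ee

A dual path from $x$ to the outside of $\Lambda_r(x)$ visits all the tiles of some chain. For each marked center $y$ which is not bad, the path crosses a settled dimer in $\Lambda_{2R+1}(y)$. Outside $\mathcal E(x,r)$ it therefore crosses at least $k/2\ge cr$ different edges of $m$.
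\end{proof}

\begin{theorem}\label{infinite}
For $n\ge3$, the union of $n$ independent uniform dimer covers of $\Z^2$ almost surely has exactly one infinite component. The probability that a given dual vertex lies in a face of diameter at least $r$ is at most $Ce^{-cr}$. So is the probability that a given vertex lies in a finite component of diameter at least $r$.
\end{theorem}

\begin{proof}
The bound for faces is contained in Theorem \ref{main}. In particular all faces are bounded. Two infinite components would be separated by an infinite vacant path, so there is at most one.

A vacant cycle which surrounds the origin and passes through $x$ has diameter at least $|x|$. Summing over $x$, the probability that a vacant cycle of diameter at least $r$ surrounds the origin is at most $\sum_xCe^{-c\max(r,|x|)}\le Ce^{-cr}$. This gives the bound for finite components. If all components were finite, there would be a vacant cycle around each box $\Lambda_r(0)$, which has probability zero.
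\end{proof}

\section{Application: boundary nodes}\label{nodescn}

We now take the half plane with boundary nodes, as in \cite{KS}. Fix real numbers $z_1<\dots<z_k$. Give each a type, black or white, and a color in $\{1,2,3\}$, so that each color has equally many points of the two types. For large $N$, the $j$th \emph{node} is a vertex of the bottom row, of the given type, within distance $2$ of $Nz_j$.

Let $S_i$ be the set of nodes whose color is not $i$. Let the $D_i$ be independent uniform dimer covers of the half plane with $S_i$ removed, defined as local limits from Temperleyan rectangles. Their union is the random multiweb with the given node colors. It has degree $1$ at the nodes and degree $3$ elsewhere.

\begin{theorem}\label{nodes}
With probability at least $1-C\exp(-cN^{1/3})$, all $k$ nodes lie in the same component of the web.
\end{theorem}

In particular the nodes are still connected with probability tending to $1$ if we condition on any reduced web class whose limiting probability is positive.

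\begin{proof}
We first compare with the model without nodes. Let $\G$ be a large Temperleyan rectangle and $D$ a dimer cover of $\G\setminus S_i$. A cycle of arrows would enclose an odd number of vertices, none of them nodes, so there is no such cycle. The even arrows thus form a spanning tree. The dual odd tree consists of the odd arrows and the edges through the white vertices of $S_i$. We can recover $D$ from the unoriented trees, since all arrows lead to a root or to a black vertex of $S_i$.

So the unoriented trees have the uniform law conditioned on a certain event. The probability of this event is the ratio of the numbers of dimer covers of $\G\setminus S_i$ and of $\G$. The nodes are on the outer face, so the ratio is $|\det(K^{-1}(b,w))_{b,w\in S_i}|$, where $K$ is the Kasteleyn matrix. On the bottom row of the half plane, in a suitable gauge, $K^{-1}(b,w)=\frac2{\pi(b-w)}+O(|b-w|^{-2})$; see \cite{Ken00,KW}. A Cauchy determinant does not vanish, so in the limit the ratio is at least $cN^{-|S_i|/2}$. Consequently
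\be\label{compare}\Pr\nolimits_{\rm nodes}(\mathcal A)\le CN^k\Pr(\mathcal A)\ee
for any event $\mathcal A$ depending on finitely many edges of the unoriented trees. In a box away from the nodes, the settled dimers of these trees belong to $D_i$, by the same count of vertices and edges as before.

Let $\tau$ be a multiple of $4$ close to $N^{1/3}$, and let $Q=[-C_2N,C_2N]\times[\tau/2,\tau]$ with $C_2>1+\max|z_j|$ an integer. Apply (\ref{peierls}) with $r=\tau/10$ at each dual vertex of $Q$ at height $3\tau/4+1/2$, and use (\ref{compare}). Outside an event of probability $C\exp(-cN^{1/3})$, no vacant path crosses $Q$ from top to bottom. Then the web contains a path crossing $Q$ from left to right. It remains to connect each node to this path.

Let $R$ be an even integer close to $N^{1/2}$ and $M$ a large integer. Call an even point $x$ of the real axis a \emph{barrier} if
\begin{itemize}
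\item[(i)] for each of the three covers, all black vertices in $\Lambda_R(x)$ are settled in $\Lambda_{MR}(x)$, and
\item[(ii)] no path alternating between two of the covers crosses $[x-R,x+R]\times[1,\tau]$ from left to right.
\end{itemize}
This event depends only on the unoriented trees in $\Lambda_{MR+2}(x)$. We claim that in the model without nodes it has probability at least $1/2$, if $M$ and then $N$ are large.

Condition (ii) has probability tending to $1$ by Theorem \ref{loops}, because $\tau/R\to0$ and $\CLE$ loops do not touch the real axis. For (i), an unsettled even vertex lies on a branch from $\partial\Lambda_{MR+2}(x)$ which enters $\Lambda_R(x)$. By (T1) and (T2) at scale $MR$, this is unlikely for large $M$. The past of an odd vertex is enclosed by the real axis and the two even branches which start on either side of its arrow. By (T1) and (T2) at scale $R$, all even branches from $\Lambda_{2R}(x)$ stay in $\Lambda_{MR}(x)$ with probability close to $1$ for large $M$. This proves the claim.

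Let $c_0<1$ be less than half the smallest gap between the $z_j$. On each side of each node, within distance $c_0N$, place $c\sqrt N$ disjoint boxes $\Lambda_{LMR}(x)$ centered on the real axis and containing no node. By the half plane case of Lemma \ref{mixing}, with $MR$ in place of $R$, each center is a barrier with conditional probability at least $C_1^{-6}/2$ given the odd arrows outside its box. By (\ref{compare}), in the model with nodes every node has a barrier on each side, except with probability $C\exp(-c\sqrt N)$.

A node of color $i$ is the endpoint of an alternating path in $D_i\cup D_j$, for $j\ne i$. This path is infinite or ends at another node, so it travels farther than $c_0N$. It cannot pass a barrier while staying at height at most $\tau$. It therefore rises above height $\tau$ within horizontal distance $c_0N$ of the node, and meets the crossing of $Q$.
\end{proof}

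\section{Scaling limit}\label{limitscn}

For dual vertices $x,y$ of $\Z^2$, let $d(x,y)$ be the least number of edges of the web crossed by a dual path from $x$ to $y$. This is the graph distance between the faces of $x$ and $y$ in the planar dual of the web. For two covers it is the number of loops separating $x$ from $y$. Its mean is then the variance of a height difference, which has order $\log|x-y|$. For three or more covers it grows linearly.

\begin{theorem}\label{shape}
For each $n\ge3$ there is a deterministic norm $\|\cdot\|$ on $\R^2$ such that almost surely, for every $x$,
$$\lim_{|y|\to\infty}\frac{d(x,y)}{\|y-x\|}=1.$$
\end{theorem}

\begin{proof}
The function $d$ is a first passage distance with weights in $\{0,1\}$. The weights are stationary and ergodic, since the uniform measure is mixing. By Boivin's shape theorem \cite{Boi} there is a seminorm such that almost surely $d(x,y)=\|y-x\|+o(|y|)$. By Theorem \ref{main}, $\|y\|\ge c|y|$.
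\end{proof}

\end{document}
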